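\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\dist}{dist}

\title{Dynamic weighted matching in planar bipartite graphs in sublinear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the minimum weight of a perfect matching in a planar bipartite graph can be maintained exactly in amortized expected time $\Ot(n^{4/5})$ per unit change of an edge weight. The same bound holds for minimum-cost flow in planar networks with unit capacities.

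The method also maintains the maximum weight of a matching under edge insertions and deletions, in time $\Ot(Wn^{6/7})$ per update for integer weights up to $W$. For small weights, these results break the linear barrier given by one augmenting path search per update.

The proof shows that a few unit changes can move an optimal primal-dual pair a long way, but only in a form that can be stored on the boundaries of a planar division. A randomized search then finds augmenting cycles while looking inside very few pieces.
\end{abstract}

\tableofcontents

\section{Introduction}

The assignment problem asks for a perfect matching of least weight in a bipartite graph. It has been a testing ground for combinatorial optimization since Kuhn's Hungarian method \cite{Kuh55}. That method contains a dynamic algorithm: when one weight changes, a single shortest path computation in the residual graph restores optimality. In a planar graph with $n$ vertices this takes time $\Ot(n)$, where $\Ot$ hides powers of $\log n$.

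For other basic problems, planarity allows exact updates in much less than linear time. Distances can be maintained in time $\Ot(n^{2/3})$ \cite{FR06,Kle05,KMNS12}, and so can undirected maximum flows \cite{INSW11}. These algorithms cut the graph into pieces, summarize each piece, and recompute only the summary of the piece that was updated.

Matchings do not fit this pattern. Changing one weight by one can flip an alternating cycle that visits every piece, and every summary of the residual graph is then out of date. The purpose of this paper is to show that the old summaries can still be used.

\subsection{Dynamic matching in planar graphs: existing and new results}

Abboud and Dahlgaard \cite{AD16} proved a conditional lower bound of $n^{1/2-o(1)}$ per operation for maximum weight matching in planar bipartite graphs with polynomially large weights. They also noted that the linear update time above was the best known for planar graphs, even without weights. We know of no published improvement. This leaves the following question.

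\begin{problem}\label{P:main}
Can the weight of an optimal matching in a planar bipartite graph be maintained exactly in time $O(n^{1-\epsilon})$ per update, for some $\epsilon>0$?
\end{problem}

We give a positive answer when the weights are at most a small power of $n$.

\begin{theorem}\label{T:mwm}
Consider a bipartite graph on $n$ vertices with a fixed bipartition and weights in $\{1,\dots,W\}$, subject to edge insertions and deletions that keep it planar. The maximum weight of a matching can be maintained in amortized expected time $\Ot(Wn^{6/7})$ per update.
\end{theorem}

In all our results the preprocessing time is $n^{1+o(1)}$, the answers are always correct, and the updates may be chosen adaptively. We assume that the weights and the number of updates are polynomially bounded, so that all numbers fit in $O(1)$ machine words.

\subsection{The main result: perfect matchings and minimum-cost flows}

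Requiring the matching to be perfect changes the problem, since the dual variables can then be of order $n$ even if all weights are $0$ or $1$. Our main theorem covers this case. It restricts only the size of the changes, and not the size of the weights.

\begin{theorem}[Main]\label{T:main}
The following quantities can be maintained in amortized expected time $\Ot(n^{4/5})$ per update, where an update adds $1$ or $-1$ to the weight or cost of one edge.
\begin{enumerate}
\item The minimum weight of a perfect matching in a planar bipartite graph with $n$ vertices and integer weights.
\item The minimum cost of a flow with fixed integer supplies and demands, in a planar directed graph with $n$ edges, unit capacities and integer costs.
\end{enumerate}
An optimal solution is kept implicitly, and its value on any edge can be read in time $\Ot(n^{2/5})$.
\end{theorem}

In particular, for weights in $\{0,\dots,W\}$ an arbitrary weight change takes time $\Ot(Wn^{4/5})$. Our bounds are not sublinear for arbitrary polynomial weights, and in that generality Problem \ref{P:main} remains open.

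Here is an application to last passage percolation. For an $m\times m$ integer array and $k\le m$, let $L_k$ be the largest total weight of $k$ disjoint up-right lattice paths from $(1,1),\dots,(1,k)$ to $(m,m-k+1),\dots,(m,m)$. For nonnegative entries, this is the number of boxes in the first $k$ rows of the RSK shape \cite{Gre74}.

\begin{corollary}\label{C:lpp}
For any given $k$, the value $L_k$ can be maintained under unit changes of the entries in amortized expected time $\Ot(m^{8/5})$, uniformly in $k$.
\end{corollary}

\subsection{Proof strategy}

We rebuild the data structure after every $g$ updates, and measure flows and dual potentials relative to their values at the last rebuild. The proof has three steps.

The first step is an energy bound. The flow may have changed on most edges, and so may the potential difference, but there are only $O(g)$ edges on which \emph{both} have changed. In a piece with no such edge, the flow and the potential decouple. Each can be recovered from its boundary values by shortest paths in a graph fixed at the last rebuild, in the dual for the flow and in the primal for the potential. We call such a piece closed, and store only its boundary values.

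The second step is the search for an augmenting cycle, and it is the heart of the paper. The boundary values do not tell us which terminals of a closed piece can reach which. The dual distances give an underestimate, since they miss edges that have recently become tight. The primal distances give an overestimate, since they allow a path to run along edges that are already full. The full edges form only $O(g)$ directed paths, which we call strands, and the search occupies an initial segment of each one. We show that the overestimate can be trusted unless it touches an unoccupied part of a strand, and that this is visible from the boundary. Many pieces may fail this test at once. However, if we inspect them in random order, each inspection tends to push the search so far along a strand that most of the others pass. Only $\Ot(g^2)$ pieces are opened.

The last step restores the data structure. Here the main point is to remove all cycles from the strands, which takes one shortest path computation in the dual.

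\subsection{Future research directions}

The energy bound is proportional to the total size of the changes, so large weights seem to require a new idea.

\begin{problem}
Find a sublinear update time that depends only polylogarithmically on the weights.
\end{problem}

\begin{problem}
Extend Theorem \ref{T:main} to perfect matchings in nonbipartite planar graphs.
\end{problem}

\begin{problem}
Can the exponent $4/5$ be lowered to $2/3$, the exponent of \cite{FR06} for distances?
\end{problem}

\subsection{Background and related work}

In general graphs, the size of a maximum matching can be maintained by algebraic methods \cite{San07,BNS19}, but the update time is superlinear in $n$. Much faster algorithms are known if a factor $1+\epsilon$ is allowed \cite{GP13,PS16}. For bipartite matchings that need not be perfect, small weights can be removed by the unfolding of Kao, Lam, Sung and Ting \cite{KLST01}, at the price of planarity. Static minimum-cost flow takes nearly linear time in planar graphs \cite{DGG22} and almost linear time in general \cite{CKL22}.

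The closest techniques to ours are the static scaling algorithms of Asathulla, Khanna, Lahn and Raghvendra \cite{AKLR18}, Lahn and Raghvendra \cite{LR19}, and Karczmarz and Sankowski \cite{KS19}. They also search a compressed residual graph. They rebuild each piece that an augmenting path visits, and use scaling to make the paths short on average. In the dynamic setting every path may be long.

We use several standard tools: divisions with few holes \cite{KMS13}, dense distance graphs and their Monge structure \cite{FR06,Kle05,MW10,KMNS12}, the description of planar flows by dual distances \cite{Has81,MN95}, and the extremal circulations of Khuller, Naor and Klein \cite{KNK93}. Augmenting along a shortest path of exchanges is familiar from matroid intersection, see \cite{Sch03}. Our use of a random order is in the spirit of randomized linear programming \cite{Sei91,Cla95}.

\section{Main results in detail: one epoch of updates}\label{S:results}

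A \textbf{network} is a directed graph with unit capacities and integer costs $c$. A \textbf{circulation} is a function $f$ from the edges to $\{0,1\}$ that is conserved at every vertex. An edge with $f(e)=1$ is \textbf{full}. A \textbf{potential} is an integer function $v$ on the vertices, and the \textbf{tension} of an edge $e=(x,y)$ is $\tau(e)=v(y)-v(x)$. Conservation gives
\begin{equation}\label{E:orth}
\sum_e f(e)\tau(e)=0.
\end{equation}
Every edge $e=(x,y)$ has one \textbf{residual arc}. If $e$ is not full, this is $x\to y$, with \textbf{slack} $c(e)-\tau(e)$. If $e$ is full, it is $y\to x$, with slack $\tau(e)-c(e)$. An arc is \textbf{tight} if its slack is zero. We call $(f,v)$ an \textbf{optimal pair} if all slacks are nonnegative. A circulation has minimum cost if and only if it belongs to an optimal pair \cite{Sch03}.

An \textbf{apex network} consists of an orientation of a simple planar graph on $n$ vertices, together with one more vertex $z$ that is joined to each other vertex by at most three \textbf{apex edges}. We allow two kinds of \textbf{update}. The first changes one cost by $\pm1$. The second is a \textbf{safe insertion}. This adds an edge $e$, not incident to $z$, such that $c(e)\ge\tau(e)$ for every optimal pair of the current network or of an earlier one. An inserted edge need not respect planarity.

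\begin{theorem}\label{T:epoch}
Suppose we are given an apex network, an optimal pair, and integers $b,g$ with $b_0\le b\le\sqrt n$ and $1\le g\le n$, where $b_0$ is an absolute constant. Assume one of the following.
\begin{enumerate}
\item[(a)] There are no apex edges and no insertions. Set $\Phi=1$.
\item[(b)] At all times, each vertex other than $z$ has in-degree at most one or out-degree at most one. Set $\Phi=b$.
\end{enumerate}
After preprocessing in time $\Ot(\Phi n)$, we can maintain the minimum cost of a circulation through $g$ updates, each in expected time
\[
\Ot\left(n/b+g^2b^2\right).
\]
The value of the current optimal circulation on any edge can be read in time $\Ot(b^2)$, and an optimal pair can be written out in time $\Ot(n)$.
\end{theorem}

If we restart after every $g$ updates, the amortized time per update is
\begin{equation}\label{E:time}
\Ot\left(\Phi n/g+n/b+g^2b^2\right).
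\end{equation}
The first optimal pair can be computed in time $n^{1+o(1)}$ by \cite{CKL22}.

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:lpp} given Theorem \ref{T:epoch}]
For part 2, fix one feasible flow, reverse its edges and negate their costs. Feasible flows now correspond to circulations, and the costs differ by the current cost of the fixed flow. Subdividing edges makes the graph simple. Apply case (a) with $g=b=\lceil n^{1/5}\rceil$ in \eqref{E:time}.

Part 1 is the case where all edges point from one side of the bipartition to the other and all supplies and demands are one. For the corollary, replace each lattice site by an edge whose cost is minus its weight. This preserves planarity, because the incoming edges at each site are consecutive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mwm} given Theorem \ref{T:epoch}]
Let $U,V$ be the two sides. Direct each edge from $U$ to $V$, with cost equal to minus its weight. For $x\in U$ add one edge $(z,x)$ and two edges $(x,z)$. For $y\in V$ add one edge $(y,z)$ and two edges $(z,y)$. All apex edges have cost zero. The minimum cost of a circulation is minus the maximum weight of a matching, and (b) holds.

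Two parallel apex edges are never both full. Hence every optimal pair satisfies $v(x)\ge v(z)\ge v(y)$ for $x\in U$ and $y\in V$, so inserting $(x,y)$ with cost zero is safe. We then lower its cost in at most $W$ unit steps. To delete an edge, raise its cost to $1$ in unit steps. No optimal circulation uses it after that, and we discard it at the next restart. The edges that remain at a restart form a planar graph. Now take $b=\lceil n^{1/7}\rceil$ and $g=b^2$ in \eqref{E:time}.
\end{proof}

The rest of the paper proves Theorem \ref{T:epoch}.

\section{Preliminaries}\label{S:prelim}

Embed the planar part of the initial network in the sphere, and add \textbf{dummy edges} to obtain a simple triangulation $G$. Dummy edges never carry flow and have no residual arcs. Apex edges and inserted edges are not part of $G$.

\subsection{Pieces}

We use the following form of \cite[Theorem 1]{KMS13}.

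\begin{lemma}\label{L:division}
In linear time we can find a subgraph of $G$ with $O(n/b)$ edges, the \textbf{skeleton}, each of whose faces contains $O(b^2)$ triangles of $G$ and is bounded by $O(1)$ closed walks of total length $O(b)$.
\end{lemma}

Indeed, take a $b^2$-division with few holes, and let the skeleton consist of all edges on holes.

A \textbf{piece} $P$ is a face of the skeleton. We view it as cut out along its boundary walks. It is then a connected plane graph whose faces are triangles and $O(1)$ \textbf{holes}, and the holes are bounded by disjoint cycles. The vertices and edges of these cycles are the \textbf{corners} and \textbf{sides} of $P$. Several corners may be copies of the same vertex of $G$, and we say that a corner lies in a set of vertices if that vertex does. The holes correspond to the components of the complement of $P$ in the sphere. If $b_P$ is the number of corners, then
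\begin{equation}\label{E:sizes}
\sum_P b_P=O(n/b),\qquad \sum_P b_P^2=O(n).
\end{equation}

The \textbf{edges of $P$} are the network edges of $G$ in its interior and the apex edges at its interior vertices. The \textbf{terminals} of $P$ are its corners and $z$. A path in $P$ uses only edges of $P$. It may start or end at $z$, but may not pass through $z$.

\subsection{Heights}

For an integer function $h$ on the faces of a connected plane directed graph, let $\nabla h(e)$ be the value to the left of $e$ minus the value to the right. The integer flows that are conserved everywhere are exactly the functions $\nabla h$.

Upper and lower bounds on $\nabla h$ form a system of difference constraints, and define lengths in the dual graph. The system has a solution if and only if there is no negative cycle. In that case let $d$ be the dual distance. Values prescribed on a set $\mathcal F$ of faces extend to a solution if and only if $h(F')-h(F)\le d(F,F')$ for all $F,F'\in\mathcal F$. The \textbf{largest extension} is
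\begin{equation}\label{E:extension}
h(\cdot)=\min_{F\in\mathcal F}\big[h(F)+d(F,\cdot)\big].
\end{equation}

Fix a triangle $F_0$ incident to a skeleton edge. Let $f$ be a circulation and $S$ a set of network edges of $G$. Consider the functions $\eta$ on the faces of $G$ such that
\begin{equation}\label{E:lift}
\eta(F_0)=0,\qquad 0\le f+\nabla\eta\le1\ \text{ on } S,\qquad \nabla\eta=0\ \text{ off } S.
\end{equation}
The largest such $\eta$ is the distance from $F_0$ for dual lengths in $\{0,1\}$. To \textbf{lift $f$ on $S$} is to replace $f$ by $f+\nabla\eta$ for this $\eta$. This operation comes from \cite{KNK93}.

\begin{lemma}\label{L:lift}
After lifting on $S$, no cycle of residual arcs of edges in $S$ has $F_0$ on its right.
\end{lemma}

\begin{proof}
Otherwise we could add $1$ to $\eta$ on all faces to the left of the cycle.
\end{proof}

\subsection{Distances between holes}

The next lemma collects the known data structures that we need.

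\begin{lemma}\label{L:monge}
Consider a plane directed graph of size $q$ with integer lengths, and $k$ marked vertices lying on $O(1)$ faces. In time $\Ot(q+k^2)$ we can either detect a negative cycle or preprocess the graph so that the following holds. Given any numbers $p(i)$ at the marked vertices, set
\[
M(i,j)=\dist(i,j)+p(i)-p(j).
\]
\begin{enumerate}
\item After time $\Ot(k)$, we can find the minimum of $M$ on $I\times J$ in time $\Ot(1)$, whenever each of $I,J$ is an interval in the cyclic order on one face.
\item If $M\ge0$, then the complete directed graph with lengths $M$ can take part in a run of Dijkstra's algorithm at total cost $\Ot(k)$. In particular, if rows are activated one at a time, then in total time $\Ot(k)$ we can report each column when it first has a zero in an active row.
\end{enumerate}
\end{lemma}

Negative lengths are handled by \cite{FR06}, and the distances are computed by \cite{Kle05}, with prohibitively long edges added to make them finite. For one face, the upper and lower triangles of the distance matrix are partial Monge matrices. For two faces, the matrix is the minimum of $O(1)$ Monge matrices, each indexed by rotations of the two cyclic orders \cite{MW10}. Adding $p(i)-p(j)$ preserves these properties. Part 1 is then the submatrix data structure of \cite{KMNS12,GMW14}, and part 2 is the Monge heap of \cite{FR06}; see also \cite{GK18}.

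\section{Storing an optimal pair on the skeleton}\label{S:storage}

In this section we prove the energy bound, describe what is stored for each piece, and show which reachability questions can be answered from the stored data.

\subsection{The energy bound}

We first normalize. Lift the initial circulation on the network edges of $G$ that have slack zero; the pair stays optimal. Then replace every edge by its residual arc, with cost equal to its slack. Circulations of the old and new networks correspond by symmetric difference, and potentials by subtraction. Slacks are preserved, and a unit change of cost is still a unit change.

From now on we work in the new network. The initial pair is $(0,0)$, all initial costs are nonnegative, and inserted edges arrive with nonnegative cost. Writing $x_+$ and $x_-$ for positive and negative parts, at all times we have
\begin{equation}\label{E:negative}
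\sum_e c(e)_-\le g.
\end{equation}
In case (b), a circulation has at most four full edges at any vertex other than $z$.

An edge is \textbf{changed} if it has been inserted or its cost has been updated. It is \textbf{flat} if it is an unchanged network edge of $G$ with cost zero. By Lemma \ref{L:lift},
\begin{equation}\label{E:base}
\text{no directed cycle of flat edges has $F_0$ on its right.}
\end{equation}
Given an optimal pair, a full edge is \textbf{ordinary} if it is flat and has tension zero. An edge is \textbf{special} if it is changed, or if it is full and not ordinary.

After $i\le g$ updates, our pair will satisfy the following conditions.
\begin{enumerate}
\item[(I1)] The pair $(f,v)$ is optimal, $-i\le v\le 0$, and at most $2i$ apex edges are full.
\item[(I2)] The ordinary edges contain no directed cycle.
\end{enumerate}

\begin{lemma}[Energy bound]\label{L:energy}
Assume (I1).
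\begin{enumerate}
\item There are at most $4g$ special edges.
\item The sum of $(v(x)-v(y))_+$ over all tight arcs $x\to y$ is at most $2g$.
\item If (I2) holds, then the ordinary edges can be partitioned into at most $4g$ directed paths, with $v$ constant on each.
\end{enumerate}
\end{lemma}

\begin{proof}
A full edge has $\tau\ge c$. By \eqref{E:orth} and \eqref{E:negative},
\begin{equation}\label{E:energy}
\sum_{e\text{ full}}\tau(e)_+=\sum_{e\text{ full}}\tau(e)_-\le g.
\end{equation}
An unchanged full edge of $G$ has $\tau\ge c\ge0$, so it is either ordinary or has $\tau\ge1$. There are at most $g$ of the latter kind, at most $g$ changed edges, and at most $2g$ full apex edges. This gives part 1.

The potential drops by $c(e)_-$ along a tight forward arc, and by $\tau(e)_+$ along a reversed one. Part 2 follows from \eqref{E:negative} and \eqref{E:energy}. Finally, the ordinary edges form an acyclic flow obtained from a circulation by removing at most $4g$ edges. This gives part 3.
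\end{proof}

We call the paths in part 3 \textbf{strands}. They appear only in the analysis.

\subsection{Closed pieces}

An \textbf{admissible flow} in a piece $P$ is a $\{0,1\}$-valued flow on its flat edges that is conserved at its interior vertices. Its \textbf{divergence} $\beta(x)$ at a corner $x$ is the net flow from $x$ into $P$. An \textbf{admissible potential} is one with $\tau\le c$ on all edges of $P$.

We call $P$ \textbf{plain} for an optimal pair if no special edge belongs to $P$ or ends in its interior. Equivalently, no changed edge does so, and both $f$ and $v$ are admissible in $P$.

\begin{lemma}[Decoupling]\label{L:decouple}
Let $P$ be plain for an optimal pair. Inside $P$, replace $f$ by any admissible flow with the same divergence, and $v$ by any admissible potential with the same values at the terminals. The result is an optimal pair for which $P$ is plain.
\end{lemma}

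\begin{proof}
The sum of $f\tau$ over the edges of $P$ equals $-\sum_x\beta(x)v(x)$, so the replacement does not change it. It was zero before. Afterwards every term is at most zero, so every full edge has $\tau=0=c$. The other edges have $\tau\le c$.
\end{proof}

The \textbf{flux} of $P$ is the vector $\varphi$ indexed by its holes, where $\varphi_H$ is the net flow into $P$ from the corners of $H$. In a plain piece its entries sum to zero. We call it \textbf{simple} if at most two entries are nonzero.

\begin{lemma}\label{L:flux}
Assume (I1). In case (a) all fluxes are zero. In case (b) their entries are $O(b)$, and all but $O(g)$ pieces have simple flux.
\end{lemma}

\begin{proof}
Let $Y$ be the set of vertices of $G$ incident to a full apex edge or an inserted edge. Then $|Y|\le4g$, and $Y$ is empty in case (a). The restriction of $f$ to $G$ is conserved outside $Y$. Hence $\varphi_H=0$ unless the component of the complement of $P$ corresponding to $H$ meets $Y$.

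The faces and the connected components of the skeleton form a tree under incidence. Mark each node of this tree that contains a vertex of $Y$. A piece with three nonzero entries is a branch point of the subtree spanned by the marked nodes, so there are at most $|Y|$ such pieces. In case (b), each of the $O(b)$ vertices on a hole contributes at most $4$ to $|\varphi_H|$.
\end{proof}

We next describe admissible flows by heights. On a hole $H$ with $k$ corners, number the corners $0,\dots,k-1$ and the sides $1,\dots,k$, so that side $i$ runs from corner $i-1$ to corner $i$ (mod $k$) with a triangle $F_i^P$ of $P$ on its left. We drop the superscript, and regard the indices of different holes as distinct.

For an integer vector $\varphi$ with sum zero, let $\chi_\varphi$ be the integer flow on a fixed spanning tree of $P$ that has divergence $\varphi_H$ at corner $0$ of each hole $H$, and is conserved elsewhere. The tree may use sides and dummy edges, and $\chi_\varphi$ may take any sign. Given a vector $\beta$ with flux $\varphi$, define a flow $\omega_\beta$ on the sides of each hole, and a flow $\psi_\beta$ on $P$, by
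\begin{equation}\label{E:omega}
\omega_\beta(i)=-\sum_{i\le x<k}\beta(x),\qquad \psi_\beta=\chi_\varphi+\omega_\beta.
\end{equation}
Then $\psi_\beta$ has divergence $\beta$. Every integer flow with this divergence has the form $\psi_\beta+\nabla h$, where $h$ is a function on the triangles and holes. It is admissible if and only if
\begin{align}
0\le\chi_\varphi(e)+\nabla h(e)&\le\one(e\text{ is flat})&&\text{for each edge $e$ of $G$ inside $P$,}\label{E:inside}\\
h(F_i)&=h(H)-\psi_\beta(i)&&\text{for each side $i$ of each hole $H$.}\label{E:sides}
\end{align}
The system \eqref{E:inside} depends on $\beta$ only through $\varphi$. If it is solvable, let $d_\varphi$ be its dual distance, and for holes $H,H'$ set
\begin{equation}\label{E:m}
m_{HH'}(\beta)=\min_{i\in H,\,j\in H'}\big[d_\varphi(F_i,F_j)+\psi_\beta(j)-\psi_\beta(i)\big].
\end{equation}

\begin{lemma}\label{L:feasible}
An admissible flow with divergence $\beta$ exists if and only if \eqref{E:inside} is solvable and the matrix $m(\beta)$ has no negative cycle, loops included.
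\end{lemma}

\begin{proof}
The values \eqref{E:sides} extend to a solution of \eqref{E:inside} exactly when $h(H')-h(H)\le m_{HH'}(\beta)$ for all $H,H'$.
\end{proof}

We can now describe the data structure. Each piece is \textbf{open} or \textbf{closed}. A vertex is \textbf{visible} unless it is interior to a closed piece, and an edge is \textbf{open} unless it is an edge of a closed piece. We store $v$ on visible vertices and $f$ on open edges. For a closed piece we store its flux, its divergence, and the \textbf{side heights} $h(F_i)$ of a solution to \eqref{E:inside} and \eqref{E:sides}. The flux and side heights determine the divergence.

These data \textbf{represent} a pair $(f,v)$ on the whole network. In a closed piece the flow is $\chi_\varphi+\nabla h$, where $h$ is the largest extension of the side heights. The potential is
\begin{equation}\label{E:v}
v(y)=\min\Big(0,\ \min_{a}\big[v(a)+\dist_P(a,y)\big]\Big),
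\end{equation}
where $a$ ranges over the terminals and $\dist_P$ is the distance in $P$ for the costs $c$. If the terminal values lie in $[-i,0]$ and have some admissible extension, then \eqref{E:v} is an admissible extension with values in $[-i,0]$. To \textbf{open} a piece is to compute the represented pair inside it. This takes time $\Ot(b^2)$ by shortest paths and does not change the pair.

Between updates, the represented pair satisfies (I1), (I2) and the following.
\begin{enumerate}
\item[(I3)] Every closed piece is plain and has simple flux. Only $O(g)$ pieces are open.
\end{enumerate}
Initially all pieces are closed and all stored values are zero. This represents $(0,0)$, since the initial flow was lifted.

In the preprocessing we apply Lemma \ref{L:monge} to $\dist_P$ between the corners of each piece, and compute the distances to and from $z$ directly. We also apply it to $d_\varphi$, with one marked vertex for each side. We do this for every
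\[
\varphi=k(\one_H-\one_{H'})+(\one_K-\one_{K'}),
\]
where $H,H',K,K'$ are holes and $k$ is in the range allowed by Lemma \ref{L:flux}. There are $O(\Phi)$ such vectors. By \eqref{E:sizes}, the total time is $\Ot(\Phi n)$.

\subsection{Reachability along flat edges}

For corners $x,y$ of a closed piece $P$, write $x\Rightarrow y$ if there is a path in $P$ from $x$ to $y$ made of tight residual arcs of flat edges. We call this an \textbf{exchange}.

\begin{proposition}\label{P:exchange}
Suppose that corners $x$ of a closed piece $P$ are presented one at a time. In total time $\Ot(b_P)$ we can report, for each $x$, all corners $y$ with $x\Rightarrow y$ that have not yet been reported.
\end{proposition}

\begin{proof}
We first claim that $x\Rightarrow y$ if and only if $v(x)=v(y)$ and $\beta'=\beta+\one_x-\one_y$ is the divergence of an admissible flow. One direction follows by flipping the path. For the other, the difference of the two admissible flows contains a path of residual arcs of flat edges from $x$ to $y$. Since $P$ is plain, the potential does not increase along this path. Thus it is constant, and every arc is tight.

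Now fix the holes containing $x$ and $y$, and if they coincide, fix the order of $x$ and $y$. There are $O(1)$ cases, and in each case the flux $\varphi'$ of $\beta'$ is a fixed preprocessed vector. If \eqref{E:inside} is not solvable for $\varphi'$, there is nothing to report. Otherwise define
\[
M(i,j)=d_{\varphi'}(F_i,F_j)+(\chi_{\varphi'}+\omega_\beta)(j)-(\chi_{\varphi'}+\omega_\beta)(i).
\]
This matrix does not depend on $x$ or $y$. By \eqref{E:omega} and \eqref{E:m},
\[
m_{HH'}(\beta')=\min_{i\in H,\,j\in H'}\big[M(i,j)+\sigma(j)-\sigma(i)\big],\qquad \sigma(i)=\one(i\le y)-\one(i\le x),
\]
where a comparison between indices on different holes is false. Let $\mu_{HH'}$ be the minimum of $M$ on $H\times H'$. Since $|\sigma|\le1$, only entries at most $\mu_{HH'}+4$ matter.

The corners $x,y$ cut the sides of the holes into $O(1)$ intervals on which $\sigma$ is constant. Therefore $m(\beta')$ is determined by the truth of $O(1)$ statements of the form
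\begin{equation}\label{E:statement}
\min_{I\times J}M\le\mu_{HH'}+r,\qquad r\in\{0,\dots,4\},
\end{equation}
where $I\subset H$ and $J\subset H'$ are two of these intervals.

Each such statement is monotone in $x$ for fixed $y$, or monotone in $y$ for fixed $x$. Indeed, monotonicity in $x$ can fail only if $I$ and $J$ are the two intervals that meet at $x$. In that case at most one of them depends on $y$. So \eqref{E:statement} is equivalent to comparing $x$ with a threshold that depends on $y$, or $y$ with a threshold that depends on $x$. All thresholds can be found in time $\Ot(b_P)$ by binary search and Lemma \ref{L:monge}.1.

Represent each $y$ by the point whose coordinates are $y$, $v(y)$ and the thresholds of $y$. By Lemma \ref{L:feasible}, for fixed $x$ the points with $x\Rightarrow y$ are those in a union of $O(1)$ known boxes. The dimension is bounded, so a range tree lets us report and delete them in time $\Ot(1)$ per box and per point.
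\end{proof}

\section{Searching the tight graph}\label{S:search}

Throughout this section the represented pair $(f,v)$ is fixed and satisfies (I1)--(I3). Let $T$ be the graph of its tight residual arcs. Fix a visible vertex $s$, and let $R$ be the set of vertices reachable from $s$ in $T$.

\begin{proposition}\label{P:search}
In expected time $\Ot(n/b+g^2b^2)$, and opening $\Ot(g^2)$ pieces in expectation, we can find all visible vertices of $R$. When we finish, every full edge of a closed piece has both ends in $R$ or neither.
\end{proposition}

We describe the search, prove that it is correct, and then count the pieces it opens. Finally we explain how to extract a path.

\subsection{The search}

A \textbf{toll} is a tight arc of a closed piece whose edge is not flat. It is a forward arc, and it either raises the potential or is incident to $z$. By (I1) and Lemma \ref{L:energy}.2, the total rise of $v$ along a simple path in $T$ is at most $3g$. Hence
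\begin{equation}\label{E:tolls}
\text{a simple path in $T$ contains at most $3g+2$ tolls.}
\end{equation}
Let $T_0$ be $T$ with the tolls removed. This graph grows when a piece is opened.

The search maintains a set $X$ of visible vertices. Let $\Xb$ be the set of all vertices reachable from $X$ in $T_0$. To \textbf{saturate} is to add the visible vertices of $\Xb$ to $X$. We do this by following tight open arcs and exchanges.

A \textbf{trial path} in a closed piece is a directed path of edges with $\tau=c$. It may run forward along full edges, so it need not be a path in $T$. The potential is nondecreasing along a trial path. There is a trial path from a terminal $a$ to a terminal $y$ if and only if
\begin{equation}\label{E:zero}
\dist_P(a,y)+v(a)-v(y)=0,
\end{equation}
and the left side is always nonnegative.

A \textbf{source} of a closed piece is a corner with $\beta>0$, and a \textbf{sink} is a corner with $\beta<0$. By (I2), from either end of a full edge of the piece we can follow full edges forward to a sink, or backward to a source. Such a path is a trial path in the forward direction, and a path in $T_0$ in the backward direction. We use this repeatedly.

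Start with $X=\{s\}$ and saturate. Then perform $3g+3$ \textbf{rounds}, each with three steps.
\begin{enumerate}
\item For each closed piece $P$, let $A_P$ be the set of its terminals now in $X$. We say that $P$ \textbf{proposes} every terminal that can be reached from $A_P$ by a trial path.
\item For $j=-g,\dots,0$ in increasing order, perform \textbf{stage $j$}. List the closed pieces that propose a sink of potential $j$ outside $X$, and examine them in uniformly random order. If at its turn a piece still proposes such a sink, open it and saturate.
\item Add to $X$ all terminals proposed by pieces that are still closed, and saturate.
\end{enumerate}
The sets $A_P$ do not change during a round. After stage $j$, every sink of potential at most $j$ proposed by a closed piece lies in $X$.

\subsection{Correctness}

The first lemma says when a trial path can be trusted.

\begin{lemma}\label{L:trust}
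Let $P$ be closed, and suppose that every sink of potential at most $j$ proposed by $P$ lies in $X$. Let $\pi$ be a trial path from $A_P$ to a vertex $y$, all of whose full edges have potential at most $j$. Then some path of $T$ in $P$ leads from a terminal in $X$ to $y$.
\end{lemma}

\begin{proof}
If $\pi$ has no full edge, it is such a path. Otherwise let $y'$ be the head of its last full edge, and follow full edges from $y'$ to a sink $x$. This sink is proposed and has potential at most $j$, so it lies in $X$. Go backward from $x$ to $y'$, and then follow the rest of $\pi$.
\end{proof}

Applying Lemma \ref{L:trust} with $j=0$ in step 3 shows that $X\subset R$ at all times. For the converse, call an arc an \textbf{initial toll} if it was a toll when the search began.

\begin{lemma}\label{L:complete}
After round $i$, the set $X$ contains every visible vertex that can be reached from $s$ by a path in $T$ with at most $i$ initial tolls.
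\end{lemma}

\begin{proof}
For $i=0$ this follows from the first saturation. Let $i\ge1$, and split such a path at the vertices that are visible after round $i$. We show in order that they lie in $X$. A part with no toll is handled by saturation. Consider then a part that crosses a closed piece $P$ from a terminal $a$ to a terminal $y$, and let $e$ be its last toll. Every vertex before $e$ can be reached with at most $i-1$ initial tolls.

We first find a trial path from $A_P$ to the tail of $e$. If the part has no reversed arc before $e$, use the part itself, since $a\in A_P$ by induction. Otherwise let $y_1$ be the end of the last such arc, and follow full edges backward from $y_1$ to a source $a'$. This uses no initial toll, so $a'\in A_P$ by induction. Now go forward from $a'$ to $y_1$ and continue along the part.

Extend this trial path through $e$ and along the part, up to $y$ or to the next reversed arc. In the first case $y$ is proposed, so $y\in X$. In the second case we stop at the head $y_2$ of a full edge, and follow full edges to a sink $x$. Then $x$ is proposed, so $x\in X$. The route backward from $x$ to $y_2$ and on to $y$ lies in $T_0$, so $y\in X$ by saturation.
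\end{proof}

\subsection{The number of opened pieces}

Fix a partition of the ordinary edges into strands, and let $n_j$ be the number of strands of potential $j$.

\begin{lemma}\label{L:count}
Conditionally on everything before it, stage $j$ of a round opens $O(n_j\log n)$ pieces in expectation.
\end{lemma}

\begin{proof}
The residual arc of an ordinary edge lies in $T_0$. Hence $\Xb$ meets each strand in an initial segment. In particular, each strand has at most one \textbf{frontier edge}, with its tail in $\Xb$ and its head outside.

For a listed piece $P$, consider the endpoints of its full edges of potential $j$. Let $\Lambda_P$ consist of those that can be reached from $A_P$ by a trial path containing no full edge of potential $j$. These sets are fixed before the random order is chosen. We claim that
\begin{equation}\label{E:landing}
\Lambda_P\subset\Xb\quad\text{once $P$ has been examined.}
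\end{equation}
If $P$ is opened, apply Lemma \ref{L:trust} with $j-1$ in place of $j$. The paths it gives now consist of open arcs, so saturation finds them. If $P$ is not opened, follow full edges from $y\in\Lambda_P$ to a sink. This sink is proposed and has potential $j$, so it lies in $X$. Thus $y\in\Xb$, which proves \eqref{E:landing}.

Now suppose that $P$ is about to be opened. Then a trial path $\pi$ leads from $A_P$ to a sink $x\notin X$ of potential $j$. Since $X$ is saturated, $x\notin\Xb$. Let $y$ be the tail of the first full edge of potential $j$ on $\pi$, or let $y=x$ if there is none. Then $y\in\Lambda_P$, and there are two cases.

\textbf{Case 1: $y\notin\Xb$.} Take a strand of potential $j$ through $y$. By \eqref{E:landing}, the set $\Lambda_P$ reaches strictly further along this strand than $\Lambda_{P'}$ does for any piece $P'$ examined earlier. For a fixed strand, the $r$th piece in a uniformly random order sets such a record with probability at most $1/r$. So this case occurs $O(n_j\log n)$ times in expectation.

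\textbf{Case 2: $y\in\Xb$.} The part of $\pi$ from $y$ to $x$ has constant potential and avoids $z$, so its edges are flat. One of them leaves $\Xb$. That edge must be full, since otherwise it would be an arc of $T_0$. Thus $P$ contains a frontier edge of potential $j$. At any moment, at most $n_j$ pieces contain such an edge. If $r$ pieces remain to be examined, the next one is among them with probability at most $n_j/r$. So this case also occurs $O(n_j\log n)$ times in expectation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:search}]
By \eqref{E:tolls} and Lemmas \ref{L:trust} and \ref{L:complete}, after $3g+2$ rounds $X$ is the set of visible vertices of $R$. This is still so after the last round.

Consider a full edge of a piece that is closed at the end. If its head is in $R$, so is its tail. If its tail is in $R$, follow full edges backward to a source and forward, through this edge, to a sink. The source is in $R$, so it was in $A_P$ in the last round. Hence the sink was proposed and lies in $R$, and therefore so does the head.

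By Lemma \ref{L:energy}.3 we have $\sum_jn_j\le4g$. By Lemma \ref{L:count}, the search opens $O(g^2\log n)$ pieces in expectation. Opening and scanning a piece takes time $\Ot(b^2)$. The other open edges number $O(n/b+gb^2)$, by (I3).

Since $X$ only grows, one instance of Proposition \ref{P:exchange} for each piece serves all the saturations. Likewise, by \eqref{E:zero} and Lemma \ref{L:monge}.2, we can list each proposal when it is first made, in total time $\Ot(b_P)$ for each piece. The row and column of $z$ are handled directly. A round needs to look only at new proposals, since the earlier proposals of closed pieces are already in $X$. By \eqref{E:sizes}, all of this takes time $\Ot(n/b)$.
\end{proof}

\subsection{Extracting a path}

\begin{lemma}\label{L:path}
Let $t\in R$ be visible at the end of the search. After opening $O(g)$ more pieces, we can find a simple path from $s$ to $t$ through visible vertices, made of tight open arcs and exchanges, whose exchanges can be realized by edge-disjoint paths in $T$. The time is within the bound of Proposition \ref{P:search}.
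\end{lemma}

\begin{proof}
We trace back from $t$, linking each vertex to one that entered $X$ earlier. A vertex added by saturation is linked by the open arc or exchange that found it. Suppose instead that a new vertex $y$ was added in step 3 as a proposal of $P$. Open $P$ if it is still closed. By Lemma \ref{L:trust}, a search inside $P$ finds a path of $T$ to $y$ from a terminal that was in $X$ before that step. Since $X$ was then saturated and did not contain $y$, this path uses an arc that was then a toll. No tight arc of a plain piece lowers the potential. So this link does not lower the potential, and it either raises it or has $z$ as an endpoint.

The vertices in the chain of links are distinct. The potential drops only on links that are single open arcs, and by at most $2g$ in total. As in \eqref{E:tolls}, at most $3g+2$ links come from step 3. Once their pieces are open, $t$ is reachable from $s$ in $T_0$.

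Now use breadth-first search and Proposition \ref{P:exchange} to find a path from $s$ to $t$ with the fewest open arcs and exchanges. Realize each exchange by any path. If the paths for $x\Rightarrow y$ and a later exchange $x'\Rightarrow y'$ shared an edge, then $x\Rightarrow y'$, and there would be a shorter path.
\end{proof}

\section{Processing an update}\label{S:update}

We now complete the proof of Theorem \ref{T:epoch}. Assume that (I1)--(I3) hold. We first repair optimality, and then restore the other conditions.

\subsection{Restoring optimality}

Let $e$ be the updated edge. Open any piece that contains $e$ or has an endpoint of $e$ in its interior, and declare $e$ changed. If the residual arc of $e$ has nonnegative slack after the update, the pair is still optimal. This is always the case for a safe insertion.

Otherwise, this arc $t\to s$ was tight and now has slack $-1$. Run the search of Section \ref{S:search} from $s$, using the costs before the update.

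\textbf{Case 1: $t\notin R$.} Lower $v$ by one on $R$. Residual arcs leaving $R$ were not tight, so their slacks stay nonnegative. The slack of $t\to s$ returns to zero, and no other slack decreases. Thus the pair is optimal. By the last claim of Proposition \ref{P:search}, the full edges of closed pieces keep tension zero, so these pieces stay plain. We carry out the change only on the visible vertices of $R$.

\textbf{Case 2: $t\in R$.} Flip the edges of the closed trail formed by $t\to s$ and the path of Lemma \ref{L:path}. Tight arcs become tight arcs, and $t\to s$ becomes an arc of slack $1$. Thus the pair is optimal, and the cost falls by one. At most two apex edges are flipped. In closed pieces we flip only flat edges of tension zero, so these pieces stay plain. We carry out the change on the open edges, and add $\one_x-\one_y$ to the divergence for each exchange $x\Rightarrow y$.

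In Case 2 we still need side heights for the new divergences. If the new flux of a closed piece is simple, we compute \eqref{E:m} by Lemma \ref{L:monge}.1, solve the system of bounded size in Lemma \ref{L:feasible}, and use \eqref{E:sides}. This takes time $\Ot(b_P)$. By Lemma \ref{L:flux}, only $O(g)$ pieces have a flux that is not simple. We open each of them, using \eqref{E:v} and any solution of \eqref{E:inside} and \eqref{E:sides}. This is a shortest path problem in the planar dual of the piece, and takes time $\Ot(b^2)$ by \cite{FR06}.

In both cases, the pair now represented may differ from the pair just constructed inside pieces that were closed. By Lemma \ref{L:decouple} it is optimal as well. So (I1) holds.

\subsection{Closing pieces and removing cycles}

Close every open piece that is plain and has simple flux, reading off its side heights from its flow. By Lemma \ref{L:decouple} this preserves (I1). By Lemmas \ref{L:energy}.1 and \ref{L:flux} it gives (I3).

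Finally, let $S$ be the set of flat edges with $\tau\le0$, and lift $f$ on $S$.

\begin{lemma}\label{L:clean}
The lift can be carried out on the stored data in time $\Ot(n/b+gb^2)$. Afterwards (I1)--(I3) hold.
\end{lemma}

\begin{proof}
The set $S$ contains every flat edge of a closed piece. Inside such a piece, \eqref{E:lift} therefore says that $h+\eta$ satisfies \eqref{E:inside}. The dual distances for $\eta$ within the piece are
\[
d_\varphi(F_i,F_j)+h(F_i)-h(F_j)\ge0.
\]
Run Dijkstra's algorithm from $F_0$ on these matrices, together with the duals of the edges of $G$ in the skeleton and in open pieces. By Lemma \ref{L:monge}.2, in time $\Ot(n/b+gb^2)$ this gives $\eta$ on all triangles that lie along the skeleton or in an open piece. We update the open edges, the side heights and the divergences. The fluxes do not change.

In each closed piece, $h+\eta$ is the largest extension of its side heights, since a larger one would give a larger solution of \eqref{E:lift}. So the new data represent exactly the lifted flow $f'$.

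On $S$ we have $f\tau=0$, because a full flat edge has $\tau\ge0$. Applying \eqref{E:orth} to $f$ and $f'$ gives $\sum_Sf'\tau=0$. Every term is at most zero, so the full edges of $f'$ in $S$ have tension zero. Hence $(f',v)$ is optimal and has the same special edges as $(f,v)$. This gives (I1) and (I3).

Suppose that the ordinary edges contain a directed cycle. Its edges are flat and lie in $S$. By \eqref{E:base}, it has $F_0$ on its left. Its residual arcs then form a cycle with $F_0$ on its right, contradicting Lemma \ref{L:lift}. This gives (I2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:epoch}]
The preprocessing of Section \ref{S:storage} takes time $\Ot(\Phi n)$ and establishes (I1)--(I3). We have shown that each update preserves them. By Proposition \ref{P:search} and Lemmas \ref{L:path} and \ref{L:clean}, it takes expected time $\Ot(n/b+g^2b^2)$. This holds whatever the earlier history, since each search uses fresh randomness.

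To maintain the optimal cost in the original network, add the change in the cost of $e$ if $e$ is full there, and subtract one whenever Case 2 occurs. The flow on an edge can be read by computing the represented pair in one piece, in time $\Ot(b^2)$. Doing this for every piece writes out an optimal pair in time $\Ot(n)$.
\end{proof}

\end{document}
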